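\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\bz}{\mathbb{Z}}
\newcommand{\br}{\mathbb{R}}
\newcommand{\bc}{\mathbb{C}}
\newcommand{\bt}{\mathbb{T}}
\newcommand{\bs}{\mathbb{S}}
\newcommand{\fp}{\mathbb{F}_p}
\newcommand{\ca}{\mathcal{A}}
\newcommand{\cl}{\mathcal{L}}
\newcommand{\ltm}{LM^{-TM}}
\newcommand{\mtm}{M^{-TM}}
\newcommand{\la}{\longrightarrow}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\cok}{cok}
\DeclareMathOperator*{\colim}{colim}

\title{When does the cactus operad act on the string topology spectrum?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a closed, simply connected smooth manifold with free loop space $LM$. In \cite{CJ} Cohen and Jones realized the Chas--Sullivan product by a ring structure on the Thom spectrum $\ltm$. We ask when this structure is part of an action of the cactus operad that is standard on the constant loops. Away from the prime $2$ we show that this happens if and only if $TM$ is stably fiber homotopy trivial. At the prime $2$ such an action forces $TM\oplus TM$ to be stably fiber homotopy trivial. The main step is a $K$-theoretic analogue of a theorem of Goodwillie: for a simply connected finite complex, every reduced class in the mod $p^N$ Borel equivariant $K$-theory of the free loop space vanishes on the constant loops.
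\end{abstract}
\maketitle

\section*{Introduction}

Let $M$ be a closed, simply connected smooth manifold of dimension $d\geq 2$, with free loop space $LM$. Chas and Sullivan \cite{CS} made $H_{*+d}(LM)$ into a Batalin--Vilkovisky algebra. Voronov \cite{Vor} derived this structure from the cactus operad, which is equivalent to the operad of framed little disks. The main theorem of Cohen and Jones \cite{CJ} lifts the product to stable homotopy theory: the Thom spectrum $\ltm$ of the pullback of $-TM$ along the evaluation map $ev\colon LM\to M$ is a ring spectrum. They also described, one arity at a time, stable maps out of Thom spectra that induce the cactus operations in homology. In this paper we determine, away from the prime $2$, exactly when the cactus operad acts on the ring spectrum $\ltm$ itself.

To formulate the question, recall that Atiyah duality \cite{At} identifies $\mtm$ with the dual of $M_+$, which is an $E_\infty$ ring. The cosimplicial model of \cite{CJ} identifies the ring spectrum $\ltm$ with the topological Hochschild cohomology of $\mtm$; see \cite{Coh}, and \cite{Mor} for a detailed proof. By the solution of Deligne's conjecture \cite{MS,HA}, $\ltm$ is therefore an $E_2$ ring, and the constant loops give a map of $E_2$ rings
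$$
c\colon \mtm\la\ltm .
$$
Let $\Pi$ be a set of primes, possibly all of them, and let $R$ be the localization of the sphere spectrum $\bs$ at $\Pi$. A \emph{cactus structure} on $R\wedge\ltm$ is a lift of $R\wedge c$ to a map of algebras over the framed little disks operad, where the source carries the structure that underlies its $E_\infty$ structure. The condition on the source expresses the fact that rotation fixes the constant loops.

For a virtual bundle $\xi$ over a finite complex $X$, let $J(\xi)$ be its class in the finite group $J(X)$ of stable fiber homotopy types. We say that a class \emph{vanishes at} $\Pi$ if no prime in $\Pi$ divides its order. Thus $J(TM)$ vanishes at $\Pi$ exactly when the top cell of $M$ splits off after smashing with $R$.

\begin{theorem}\label{main}
Let $M$ be a closed, simply connected smooth manifold of dimension $d$.
\begin{enumerate}
\item If $2\notin\Pi$, then $R\wedge\ltm$ has a cactus structure if and only if $J(TM)$ vanishes at $\Pi$.
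\item For arbitrary $\Pi$, a cactus structure exists if $J(TM)$ vanishes at $\Pi$, and exists only if $2J(TM)$ vanishes at $\Pi$. When $2\in \Pi$ it exists only if $M$ is spin.
\item If $M$ is $(n-1)$-connected and $d\leq 3n-1$, then the equivalence in (1) holds for every $\Pi$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{range}
Let $p$ be a prime. The spectrum $\bs_{(p)}\wedge\ltm$ has a cactus structure for every closed, simply connected smooth $d$-manifold $M$ if and only if $d<2p$. For odd $p$, it has one for $M=\bc P^n$ if and only if $p>n$, and for $M=\mathbb{H}P^n$ if and only if $p>2n$.
\end{corollary}

\noindent\textbf{Remarks. 1.} The known constructions of coherent string operations that include loop rotation assume an orientation over the coefficient ring spectrum. Brav and Rozenblyum \cite{BR} obtain framed $E_2$ structures from Calabi--Yau structures. Barkan, Steinebrunner and Zhang \cite{BSZ} and Bianchi \cite{Bia} obtain operations of all genera. The existence statement in Theorem \ref{main} is an application of \cite{BR}, to which we add only the compatibility with constant loops. What is new is the converse. It applies to every cactus structure, whether or not its operations are Pontrjagin--Thom maps.

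\noindent\textbf{2.} At the prime $2$ the theorem is not complete. It leaves undecided the spin manifolds outside the range of (3) for which the $2$-primary part of $J(TM)$ has order exactly $2$. We also do not treat manifolds that are not simply connected, or framed $E_2$ structures for which $c$ is not a framed map.

\medskip
Let $\bt$ be the circle group, acting on free loop spaces by rotation. The Borel construction $LX_{h\bt}$ contains the subspace $X\times B\bt$ of constant loops. We will show that a cactus structure extends the normal fibration of $M$ from $M\times B\bt$ to $LM_{h\bt}$. The obstruction $2J(TM)$ then comes from the following general result.

\begin{theorem}\label{bundle}
Let $\xi$ be a real virtual bundle of rank zero over a simply connected finite complex $X$, and let $p$ be a prime. Suppose that the $p$-local stable spherical fibration of $\xi$, pulled back to $X\times B\bt$, extends over $LX_{h\bt}$. Then $2J(\xi)$ vanishes at $p$.
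\end{theorem}

Neither the factor $2$ nor the hypothesis of simple connectivity can be removed from this statement; examples are given at the end of the paper. The proof rests on a property of equivariant $K$-theory.

\begin{theorem}\label{good}
Let $X$ be a simply connected finite complex. For every prime power $p^N$, restriction to the constant loops
$$
K^*(LX_{h\bt},B\bt;\bz/p^N)\la K^*(X\times B\bt,B\bt;\bz/p^N)
$$
is the zero map.
\end{theorem}

\noindent\textbf{Remark.} For rational cohomology the corresponding statement follows from Goodwillie's theorem \cite{Goo} that the localized equivariant cohomology of $LX$ depends only on $\pi_1X$. For mod $2$ cohomology it fails when $X=S^2$. Theorem \ref{good} should be contrasted with the work of C\^ot\'e and Kartal \cite{CK}, who recover the $K$-theory of a Liouville manifold from a Tate construction completed along the action filtration. The role of holonomy in the related problem of Fourier decomposition of bundles over loop spaces was studied by Cohen and Stacey \cite{CSt}; see also \cite{Mrv}.

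\medskip
Section 1 relates cactus structures to spherical fibrations over $LM_{h\bt}$. In section 2 we study an operator on equivariant $K$-theory defined by the $p$-fold iteration of loops, and prove Theorem \ref{good}. In section 3 we combine this operator with the Adams operations to prove Theorem \ref{bundle}, and then deduce Theorem \ref{main} and its corollary.

\section{The operad structure and a spherical fibration over $LM_{h\bt}$}

In this section we construct a cactus structure when $J(TM)$ vanishes at $\Pi$, and we extract a spherical fibration from an arbitrary cactus structure. We work in the $\infty$-category of $R$-modules, and $\Hom$ denotes a function spectrum. Put
$$
B=R\wedge\mtm,\qquad Z=R\wedge\ltm,\qquad \nu_x=R\wedge S^{-T_xM}.
$$
The local system $\nu$ on $M$ is constant if and only if $J(TM)$ vanishes at $\Pi$.

Let $\ca$ be the symmetric monoidal $\infty$-category of $E_1$ algebras, so that $E_2$ algebras are the algebras in $\ca$. The $E_2$ algebra $Z$ is the center of $B$ in the sense of \cite[\S5.3.1]{HA}. That is, $E_2$ maps $C\to Z$ are the same as actions of $C$ on the object $B$ of $\ca$. Its underlying spectrum is $\Hom_{B\wedge B}(B,B)$. Hochschild cohomology commutes with localization here, because the $j$-th layer $\Sigma^{-j}M^{\wedge j}\wedge\mtm$ of its totalization tower is $(j-d)$-connective. The map $c$ classifies left multiplication. Acting on the unit of $B$ gives an $E_1$ map $ev\colon Z\to B$ with $ev\circ c=\mathrm{id}$.

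A framed $E_2$ algebra $A$ has factorization homology $\int_\Sigma A$, which is a symmetric monoidal functor on oriented surfaces and embeddings \cite{AF}. On framed surfaces it depends only on the underlying $E_2$ algebra. Nesting of annuli makes $\br^2\setminus 0$ an algebra and $\br^2$ a module over it, compatibly with rotations. Hence $A=\int_{\br^2}A$ is a $\bt$-equivariant module over
$$
\textstyle\int_{\br^2\setminus 0}A\simeq\THH(A).
$$
We order the annuli so that it is a right module. For the $E_\infty$ ring $B$ we have $\int_\Sigma B=\Sigma\otimes B$, the tensor with the space $\Sigma$ in $E_\infty$ rings \cite[\S5]{AF}. In this case the algebra is $U=S^1\otimes B$. The module is $B$, with trivial $\bt$-action, and $U$ acts through the map $\epsilon\colon U\to B$ induced by $S^1\to *$.

Brav and Rozenblyum \cite{BR} prove that $A\mapsto(A,\int_{\br^2}A,1)$ identifies the category of framed $E_2$ algebras with the category of triples $(A,Q,m)$ of the following kind: $A$ is an $E_2$ algebra, $Q$ is a $\bt$-equivariant $\THH(A)$-module, and $m\colon R\to Q$ is an invariant element such that the composite $A\to\THH(A)\xrightarrow{m}Q$ is an equivalence.

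\begin{proposition}\label{exist}
If $\nu$ is constant, then $Z$ has a cactus structure.
\end{proposition}

\begin{proof}
Poincar\'e duality gives a map $o\colon B\to\Sigma^{-d}R$ for which the pairing $(a,b)\mapsto o(ab)$ is perfect. Since $\THH$ is symmetric monoidal, the action of $Z$ on $B$ induces an equivariant left action of $\THH(Z)$ on $U=\THH(B)$. It restricts along $c$ to the multiplication of $U$. So $Q=\Hom(U,\Sigma^{-d}R)$ is an equivariant right $\THH(Z)$-module, and
$$
B\simeq\Hom(B,\Sigma^{-d}R)\xrightarrow{\ \epsilon^*\ }Q
$$
is an equivariant map of $U$-modules. Let $m=o\circ\epsilon$ be the image of $1$.

The action of $Z$ on $U=B\wedge_{B\wedge B}B$ is the cap product, that is, the action by bimodule endomorphisms on one factor. The map $Z\to Q$ determined by $m$ is therefore the composite equivalence
$$
\Hom_{B\wedge B}(B,B)\simeq\Hom_{B\wedge B}\bigl(B,\Hom(B,\Sigma^{-d}R)\bigr)\simeq\Hom(U,\Sigma^{-d}R).
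$$
We have constructed a map of triples $(B,B,1)\to(Z,Q,m)$ over $c$, and this is a cactus structure.
\end{proof}

For the converse we need two lemmas, neither of which assumes a cactus structure. Using the standard framing of the plane, the $E_2$ map $c$ makes $Z$ a $U$-module, and $c\colon B\to Z$ is $U$-linear. By adjunction we obtain a map of $B$-modules
\begin{equation}\label{cent}
B\la\Hom_U(B,Z).
\end{equation}

\begin{lemma}\label{centralizer}
The map \eqref{cent} is an equivalence.
\end{lemma}

\begin{proof}
Modules over $U$ are the same as $E_2$ modules over $B$ \cite[\S3]{Fra}. By \cite[Theorem 5.3.1.30]{HA}, $\Hom_U(B,Z)$ is therefore the underlying spectrum of the centralizer $\mathfrak{Z}(c)$, and evaluation at $1\in B$ is the canonical map $\mathfrak{Z}(c)\to Z$.

By definition, an $E_2$ map $C\to\mathfrak{Z}(c)$ is an $E_2$ map $C\wedge B\to Z$ that extends $c$. By the universal property of $Z$, this is an action of $C$ on $B\in\ca$ that commutes with left multiplication by $B$. In other words it is an action on the free left $B$-module of rank one in $\ca$. The endomorphism object of that module is $B$, acting by right multiplication. Hence the composite
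$$
\Hom_U(B,Z)\la Z\xrightarrow{\ ev\ }B,
$$
which applies an endomorphism to the unit, is an equivalence. Its composite with \eqref{cent} is $ev\circ c=\mathrm{id}$.
\end{proof}

For $x\in M$ let $R_x$ denote $R$, made into a $B$-algebra by evaluation at $x$. The next lemma is a form of Gorenstein duality; compare \cite{DGI}.

\begin{lemma}\label{gor}
The local system $x\mapsto\Hom_B(R_x,B)$ on $M$ is equivalent to $\nu$.
\end{lemma}

\begin{proof}
Let $F$ be a bounded below local system of $R$-modules on $M$. Regard $F_x$ as a $B$-module through $B\to R_x$, and form $C=\colim_MF$ in $B$-modules. The structure maps of the colimit give a map of local systems
\begin{equation}\label{unit}
F_x\la\Hom_B(R_x,C).
\end{equation}
If $F$ is constant with value $V$, then $C=M_+\wedge V=\Hom(B,V)$, and \eqref{unit} is an equivalence.

In general the target of \eqref{unit} is the totalization of the cobar construction $(M^\bullet)_+\wedge C$. Its layers are $\Sigma^{-j}M^{\wedge j}\wedge C$, and their connectivity tends to infinity because $M$ is simply connected. So the target is bounded below, and its formation commutes with $H\bz\wedge-$. Since $M$ is orientable, $H\bz\wedge\nu$ is constant. For $F=\nu$ the map \eqref{unit} is thus a homology equivalence of bounded below spectra, and hence an equivalence. Finally, Atiyah duality says that $\colim_M\nu$ is the free $B$-module on the Pontrjagin--Thom class.
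\end{proof}

\begin{proposition}\label{extend}
Suppose that $Z$ has a cactus structure. Then there is a local system $\cl$ on $LM_{h\bt}$, with fiber $\Sigma^{-d}R$, whose restriction to $M\times B\bt$ is the pullback of $\nu$ and whose restriction to $LM$ is $ev^*\nu$.
\end{proposition}

\begin{proof}
The cactus structure makes $c\colon B\to Z$ a $\bt$-equivariant map of $U$-modules. A loop $\gamma$ in $M$ gives a loop of $E_\infty$ maps $B\to R$, which is an $E_\infty$ map $U\to R$. Write $R_\gamma$ for the resulting $U$-module. The map from $LM$ to the space of $E_\infty$ maps $U\to R$ is $\bt$-equivariant. Consequently
$$
\cl_\gamma=\Hom_U(R_\gamma,Z)
$$
defines a local system on $LM_{h\bt}$.

On constant loops, the map $U\to R$ factors equivariantly through $\epsilon$. Over $M\times B\bt$ we therefore have a map of local systems
\begin{equation}\label{const}
\Hom_B(R_x,B)\la\Hom_B\bigl(R_x,\Hom_U(B,Z)\bigr)=\cl_x ,
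\end{equation}
and it is an equivalence by Lemma \ref{centralizer}. The source is pulled back from $M$, where it is $\nu$ by Lemma \ref{gor}. Since $LM$ is connected, every fiber of $\cl$ is equivalent to $\Sigma^{-d}R$.

Now forget the circle action and restrict scalars along the map $B\to U$ given by the base point of $S^1$. Then $B$ acts on $Z$ through $c$, so $ev\colon Z\to B$ is $B$-linear. This yields a map
$$
\cl_\gamma\la\Hom_B(R_{ev(\gamma)},B)
$$
of local systems on $LM$. At a constant loop it is left inverse to \eqref{const}. It is therefore an equivalence there, and by connectedness everywhere.
\end{proof}

\section{The equivariant $K$-theory of $LX$: the proof of Theorem \ref{good}}

In this section $p$ is a fixed prime and $K^*$ denotes complex $K$-theory with coefficients in $\bz/p^N$. Each group $K^j$ is the inverse limit of its values on finite subcomplexes, so it is profinite. It is killed by $p^N$. Induced maps, stable operations and multiplication by vector bundles are continuous. For $k$ prime to $p$ the Adams operation $\psi^k$ is a stable operation on $K^*$.

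For a pair of $\bt$-spaces put $K^*_\bt(Y,Y')=K^*(Y_{h\bt},Y'_{h\bt})$. Let $q$ be the canonical line bundle over $B\bt$ and let $t=q-1$. For a based $\bt$-space $Y$ let $h_*(Y)$ be the Pontrjagin dual of $K^*_\bt(Y,*)$. This is a reduced homology theory that commutes with filtered homotopy colimits, and $q$ acts on it by duality.

Let $\rho\colon\bt\to\bt$ be the $p$-th power homomorphism, and let $\rho^*Y$ be $Y$ with $\bt$ acting through $\rho$. There is a natural map $\pi\colon(\rho^*Y)_{h\bt}\to Y_{h\bt}$, and $\pi^*q=q^p$.

\begin{lemma}\label{basis}
Every $y\in K^*_\bt(\rho^*Y,\rho^*Y')$ has a unique expression $y=\sum_{i=0}^{p-1}q^i\pi^*y_i$ with $y_i\in K^*_\bt(Y,Y')$.
\end{lemma}

\begin{proof}
The map $(y_i)\mapsto\sum q^i\pi^*y_i$ is a transformation of Borel cohomology theories, so it suffices to check the free orbit $Y=\bt$, $Y'=\emptyset$. There the claim is that $K^*(BC_p)=K^*(*)[q]/(q^p-1)$.
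\end{proof}

Define $\pi_!y=y_0$. This is a continuous map of cohomology theories, and it commutes with the exact sequences for change of coefficients. The lemma gives
\begin{equation}\label{rules}
\pi_!\pi^*=\mathrm{id},\qquad \pi_!(q^py)=q\,\pi_!y,\qquad \pi_!\psi^k=\psi^k\pi_!.
\end{equation}
The last identity holds because $\psi^k(q^i\pi^*y_i)=q^{ki}\pi^*\psi^ky_i$, and $p$ divides $ki$ only if it divides $i$. When $Y$ is a point, $\pi_!$ is the operator $\psi$ of the theory of $(\varphi,\Gamma)$-modules.

The free loop space carries the equivariant power map
$$
P\colon\rho^*LX\la LX,\qquad (P\gamma)(z)=\gamma(z^p),
$$
familiar from \cite{BHM}. It is the identity on constant loops. For any $\bt$-space or pair equipped with an equivariant map $P\colon\rho^*Y\to Y$, we define an endomorphism of $K^*_\bt$ by
$$
\Theta=\pi_!\circ P^*.
$$
Its dual on $h_*$ is $\Theta_*=P_*\pi^!$, where $\pi^!$ is the dual of $\pi_!$. By \eqref{rules},
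\begin{equation}\label{semi}
\pi^!q=q^p\pi^!,\qquad \Theta_*q=q^p\Theta_*.
\end{equation}

\begin{proposition}\label{key}
Let $X$ be a simply connected based space and let $z\in h_*(LX)$. Then $\Theta_*^a(tz)=0$ for all sufficiently large $a$.
\end{proposition}

\begin{proof}
We first treat the case $N=1$ and $X=\Sigma Y$, with $Y$ connected. Here $q^p-1$ acts as $t^p$. Every $z$ is killed by a power of $t$; let $\ord(z)$ be the least $j$ with $t^jz=0$. By \eqref{semi} we must find $a$ with $\ord(\Theta_*^az)\leq p^a$.

There is a splitting of spectra with $\bt$-action \cite{CC}
$$
\Sigma^\infty L\Sigma Y\simeq\bigvee_{m\geq1}\Sigma^\infty\,\bt_+\wedge_{C_m}Y^{\wedge m}.
$$
It is the grading by word length on $\THH$ of $\Sigma^\infty_+\Omega\Sigma Y$, which is the free $E_1$ ring on $\Sigma^\infty Y$. Let $h_*(LX)=\bigoplus h_*^{(m)}$ be the resulting decomposition. The homotopy orbit spectrum of the $m$-th summand is $\Sigma^\infty(Y^{\wedge m})_{hC_m}$, which is $(m-1)$-connected. The bundle $q^m$ is trivial over $BC_m$, and modulo $p$ the series $q^m-1$ divides $t^m$. So $t^m$ kills $h_*^{(m)}$.

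Say that $z$ has \emph{dimension at most $n$} if it comes from the dual of $K^*(A)$, for some map $A\to LX_{h\bt}$ from a finite complex of dimension at most $n$. We claim that
\begin{equation}\label{third}
\text{if $z$ has dimension at most $3j$, then $t^jz=0$.}
\end{equation}
Indeed, $t$ raises the skeletal filtration by $2$. If $\dim A\leq 3j$, then $t^j$ annihilates the kernel of the restriction from $K^*(A)$ to the $K$-theory of the $j$-skeleton. Dually, $t^jz$ has dimension at most $j$. Its components with $m>j$ then vanish by connectivity, and those with $m\leq j$ vanish because $t^m$ kills $h_*^{(m)}$. This proves \eqref{third}.

Now suppose that $\ord(z)=j\geq1$. The module $h_*(LX)$ is a summand of $h_*(LX_+)$. Hence there are a finite free $\bt$-complex $V$, an equivariant map $V\to LX$, and a class $z_0\in h_*(V_+)$ mapping to $z$, with $t^jz_0=0$. Let $v$ be the dimension of the underlying space of $V$, and put $V_a=(\rho^a)^*V$. By naturality $\Theta_*^az$ is the image of
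$$
z_a=(\pi^!)^az_0\in h_*((V_a)_+)
$$
under an equivariant map $V_a\to LX$. By \eqref{semi}, $t^nz_a=0$ for $n=jp^a$. The Euler class of $q^{\oplus n}$ is a unit times $t^n$, so the Gysin sequence shows that $z_a$ comes from the sphere bundle $(V_a\times S^{2n-1})_{h\bt}$. This space fibers over $\bc P^{n-1}$ with fiber $V$. Thus $\Theta_*^az$ has dimension at most $v+2jp^a$.

For large $a$ this number is at most $3\lfloor\frac34jp^a\rfloor$, and \eqref{third} gives
$$
\ord(\Theta_*^az)\leq\tfrac34\,p^a\ord(z).
$$
Apply the same argument to $\Theta_*^az$, and continue. After $s$ steps we have an exponent $b$ with $\ord(\Theta_*^bz)\leq(\frac34)^sp^bj$. For large $s$ this is at most $p^b$, which settles the first case.

To pass to the general case we put the conclusion in a form that is preserved by extensions. For any $N$ and any based $\bt$-space $Y$ equipped with a map $P$, let
$$
h^\infty_*(Y)=\colim\bigl(h_*(Y)\xrightarrow{\Theta_*}h_*(Y)\xrightarrow{\Theta_*}\cdots\bigr),
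$$
with terms numbered from $0$. By \eqref{semi} the additive group $G=\bz[1/p]$ acts on $h^\infty_*(Y)$: the element $p^{-a}$ acts on the $b$-th term, for $b\geq a$, by $q^{p^{b-a}}$. In particular $p^{-b}$ acts on the $b$-th term by $q$. So $G$ acts trivially if and only if every $tz$ is killed by a power of $\Theta_*$.

Suppose that $A'\to A\to A''$ is an exact sequence of $G$-modules, that $p^NA=0$, and that $G$ acts trivially on $A'$ and $A''$. Then each $g\in G$ satisfies $(g-1)^2=0$ on $A$, and so $g^{p^N}=1+p^N(g-1)=1$. Since $G$ is $p$-divisible, it acts trivially on $A$. The coefficient sequences now prove the proposition for all $N$ when $X$ is the suspension of a connected space.

For general $X$ consider the simplicial resolution $X_n=(\Sigma\Omega)^{n+1}X$. Each $X_n$ is the suspension of a connected space, because $X$ is simply connected. Realization preserves fiber sequences whose bases are levelwise connected \cite[\S12]{MayG}. Since $\Omega X_\bullet\to\Omega X$ is split, this gives $|X_\bullet|\simeq X$. Applied to $\Omega X_\bullet\to LX_\bullet\to X_\bullet$, it then gives $|LX_\bullet|\simeq LX$. Form this realization in based spaces using only the face maps. Its skeletal filtration respects $\bt$ and $P$, and has quotients $\Sigma^nLX_n$. By induction $G$ acts trivially on $h^\infty_*$ of each skeleton, and hence on $h^\infty_*(LX)$.
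\end{proof}

An open subgroup of $K^j_\bt(LX,*)$ is the annihilator of finitely many classes $z$. The proposition therefore has the following dual form. For every open subgroup $O$,
\begin{equation}\label{dual}
t\,\Theta^aK^j_\bt(LX,*)\subset O\quad\text{for all sufficiently large $a$.}
\end{equation}

\begin{proof}[Proof of Theorem \ref{good}]
Let $W$ be the finite group $K^j(X,*)$, so that $K^j_\bt(X,*)=W[[t]]$. On this group $\pi^*$ is the substitution $\varphi\colon q\mapsto q^p$, and $\Theta=\pi_!$. Iterating Lemma \ref{basis} gives, for all $f\in W[[t]]$,
$$
f=\sum_{i=0}^{p^a-1}q^i\,\varphi^a\bigl(\Theta^a(q^{-i}f)\bigr).
$$
The restriction $r\colon K^j_\bt(LX,*)\to W[[t]]$ commutes with $q$ and $\Theta$. Let $f$ be in its image, and apply \eqref{dual} to $O=r^{-1}(t^2W[[t]])$. For large $a$ we find that $\Theta^a(q^{-i}f)\in tW[[t]]$ for every $i$. Hence $f\in(q^{p^a}-1)W[[t]]$. Since $q^{p^a}-1$ tends to $0$ in $(\bz/p^N)[[t]]$, it follows that $f=0$.
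\end{proof}

\section{The image of $J$ and the proofs of Theorems \ref{bundle} and \ref{main}}

In this section we bring in the Adams operations, which detect $J(\xi)$. We keep the notation of section 2. Let $k=3$ if $p=2$, and for odd $p$ let $k$ be a prime that generates $(\bz/p^2)^\times$. Define a spectrum $E$ by the cofiber sequence
$$
KU/p^N\xrightarrow{\ \psi^k-1\ }KU/p^N\xrightarrow{\ \delta\ }E.
$$

We begin with an elementary lemma. If $l$ is prime to $p$, then $q^l-1$ is $t$ times a unit of $\bz_p[[t]]$. So the substitution $q\mapsto q^l$ acts on $W((t))=W[[t]][1/t]$ for any finite abelian $p$-group $W$.

\begin{lemma}\label{invariant}
Let $l>1$ be prime to $p$. If $g\in W((t))$ is fixed by $q\mapsto q^l$, then $g\in W$.
\end{lemma}

\begin{proof}
Induction on the order of $W$ reduces us to $W=\fp$. Suppose that $g$ is not constant. Replacing it by $1/g$ or by $g-g(0)$, we may assume that it has positive valuation. Then $\fp((t))$ is a finite extension of $\fp((g))$, and the substitution fixes this subfield by continuity. So the substitution has finite order. This is impossible, since $(1+t)^{l^n}\neq1+t$ for $n\geq1$.
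\end{proof}

\begin{proposition}\label{descent}
Let $X$ be a simply connected finite complex, let $W=K^0(X,*)$, and let $w\in W$. If the pullback of $\delta w$ to $X\times B\bt$ extends to a class in $E^0(LX_{h\bt})$, then $w\in(\psi^k-1)W$.
\end{proposition}

\begin{proof}
Regard $w$ as a constant series in $W[[t]]=K^0_\bt(X,*)$. By Theorem \ref{good} we have an exact sequence
$$
0\la W[[t]]\xrightarrow{\ \partial\ }K^1_\bt(LX,X)\la K^1_\bt(LX,*).
$$
The hypothesis implies that $\delta\partial w=0$. So there is a class $u\in K^1_\bt(LX,X)$ with
\begin{equation}\label{u}
(\psi^k-1)u=\partial w.
\end{equation}
The operator $\Theta$ commutes with $\psi^k$ and $\partial$, and $\Theta w=w$. Hence each $\Theta^au$ solves \eqref{u}. The set of solutions is compact, and we replace $u$ by a cluster point of this sequence. By \eqref{dual}, $tu$ now maps to zero in $K^1_\bt(LX,*)$. Thus $tu=\partial f$ for some $f\in W[[t]]$. Applying $\psi^k$ gives
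$$
\partial\psi^kf=(q^k-1)(u+\partial w)=\partial\Bigl(\frac{q^k-1}{t}\,f+(q^k-1)w\Bigr).
$$
Since $\partial$ is injective, the element $g=f/t$ of $W((t))$ satisfies
$$
\psi^kg-g=w.
$$
Here $\psi^k$ acts both on the coefficients $W$ and by $q\mapsto q^k$.

The group $W$ is finite and $\psi^k$ is an automorphism of it. So we can choose $n\geq1$ such that $(\psi^k)^n$ is the identity on $W$ and $\sum_{i=0}^{n-1}(\psi^k)^iw=0$. Then $g$ is fixed by the substitution $q\mapsto q^{k^n}$. Lemma \ref{invariant} shows that $g\in W$, as required.
\end{proof}

We also need a standard consequence of the Adams conjecture. Write $bgl_1\bs_{(p)}$ for the spectrum that classifies $p$-local stable spherical fibrations.

\begin{lemma}\label{detect}
There is a map $e\colon bgl_1\bs_{(p)}\to E$ whose composite with $J\colon bso\to bgl_1\bs_{(p)}$ is complexification, reduced modulo $p^N$ and followed by $\delta$.
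\end{lemma}

\begin{proof}
Localize at $p$. We use three known results.
\begin{itemize}
\item Sullivan's splitting $G/O\simeq BSO\times\cok J$. The map $G/O\to BSO$ restricts to $\psi^k-1$ on the first factor, and $\cok J$ is an infinite loop space \cite[Chapters V and VIII]{MayE}.
\item The reduced mod $p$ $K$-theory of $\cok J$ vanishes \cite{HS}.
\item There is a product preserving functor $\Phi$ from based spaces to spectra with $\Phi\Omega^\infty\simeq L$, where $L$ is localization at mod $p$ $K$-theory \cite{Bou,Kuh}.
\end{itemize}
As an infinite loop space, $\cok J$ is a retract of $\Omega^\infty\Sigma^\infty\cok J$. So $\Phi(\cok J)$ is a retract of $L\Sigma^\infty\cok J=0$. Applying $\Phi$ to the infinite loop fibration $G/O\to BSO\to BSG$ therefore gives a cofiber sequence
$$
KO^\wedge_p\xrightarrow{\ \psi^k-1\ }KO^\wedge_p\xrightarrow{\ LJ\ }L\,bgl_1\bs_{(p)}.
$$
Complexification commutes with $\psi^k$, so the map $KO^\wedge_p\to KU/p^N\to E$ factors through $LJ$.
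\end{proof}

\begin{proof}[Proof of Theorem \ref{bundle}]
The bundle $\xi$ is orientable, since $X$ is simply connected. Apply $e$ to the given spherical fibration over $LX_{h\bt}$. The result extends the pullback of $\delta w$, where $w$ is $\xi\otimes\bc$ modulo $p^N$. By Proposition \ref{descent}, $\xi\otimes\bc$ is in the image of $\psi^k-1$ on $\widetilde K^0(X;\bz/p^N)$, for every $N$. These groups are finite, so we may pass to the inverse limit and obtain
$$
\xi\otimes\bc\in(\psi^k-1)\bigl(\widetilde{KU}{}^0(X)\otimes\bz_p\bigr).
$$
By the Adams conjecture \cite{Qui}, this subgroup maps to zero in $J(X)\otimes\bz_p$. The real bundle underlying $\xi\otimes\bc$ is $\xi\oplus\xi$, so $2J(\xi)$ vanishes at $p$.
\end{proof}

Before proving Theorem \ref{main} we record a consequence of Atiyah duality. Let $M^\circ$ be the complement of an open disk in $M$.

\begin{lemma}\label{puncture}
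If $\nu$ is constant on $M^\circ$, then it is constant on $M$.
\end{lemma}

\begin{proof}
Over a connected base, $\nu$ is constant if and only if the inclusion of a fiber into its Thom spectrum has a retraction. Over $M$ and over $M^\circ$ these inclusions are dual, after smashing with $R$, to the degree one maps $M_+\to S^d$ and $M^\circ/\partial M^\circ=M\to S^d$. A stable section of the second map gives one of the first.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The existence statements are Proposition \ref{exist}. Conversely, suppose that a cactus structure is given, and let $\cl$ be the local system of Proposition \ref{extend}. For $p\in\Pi$, the $p$-localization of $\Sigma^d\cl$ is an extension as in Theorem \ref{bundle} for $\xi=d-TM$. So $2J(TM)$ vanishes at $\Pi$. This proves (1) and the first sentence of (2).

For the remaining statements we use that $ev^*\nu$ descends to $LM_{h\bt}$. Its pullbacks along the action and the projection $\bt\times LM\to LM$ are then equivalent. Restricting to $\bt\times\Omega M$, we see that $\nu$ becomes constant when pulled back along
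$$
\bt\times\Omega M\la\Sigma\Omega M\la M.
$$
The first map has a stable section and $BGL_1R$ is an infinite loop space. So the pullback of $\nu$ to $\Sigma\Omega M$ is constant.

Every class in $H_2(M)$ is represented by a map $S^2\to M$, and such a map lifts to $\Sigma\Omega M$. If $2\in\Pi$, it follows that $w_2(M)=0$. This completes (2).

Finally let $M$ be $(n-1)$-connected with $d\leq3n-1$. The fiber $\Omega M*\Omega M$ of $\Sigma\Omega M\to M$ is $(2n-2)$-connected. The reduced cohomology of $M^\circ$, with any coefficients, vanishes above degree $d-n\leq2n-1$. So the inclusion $M^\circ\to M$ lifts to $\Sigma\Omega M$, and $\nu$ is constant on $M^\circ$. Lemma \ref{puncture} gives (3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{range}]
The space $BSG_{(p)}$ is $(2p-3)$-connected, and the cohomology of $M^\circ$ vanishes above degree $d-2$. If $d<2p$, then $\nu$ is constant on $M^\circ$. It is therefore constant on $M$, and a cactus structure exists.

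If $d\geq2p$, let $M$ be the sphere bundle of $H\oplus\br^{d-2p+1}$ over $\bc P^{p-1}$, where $H$ is the hyperplane bundle. This manifold is simply connected and has dimension $d$. Along a section, $TM$ is stably $(p+1)H$. The operation $P^1$, or $Sq^2$ if $p=2$, multiplies the Thom class of this bundle by $(p+1)c_1(H)^{p-1}\neq0$. So $J(TM)$ does not vanish at $p$, and if $p=2$ then $M$ is not spin. By Theorem \ref{main} there is no cactus structure.

For the projective spaces the stated inequalities say that $d<2p$, so they are sufficient. Conversely, if there is a cactus structure at an odd prime $p$, then the top cell splits off at $p$. The Chern character of every complex bundle then takes a $p$-integral value on $[M]$. For the tautological bundles these values are $\pm1/n!$ and $\pm2/(2n)!$, which forces $p>n$ and $p>2n$ respectively.
\end{proof}

\noindent\textbf{Remarks. 1.} The factor $2$ in Theorem \ref{bundle} is needed. Let $X=S^2$ and let $v$ generate $\widetilde{KO}{}^1(S^2)=\bz/2$. The circle transfer sends $ev^*v$ to a class in $KO^0(LX_{h\bt})$, whose restriction to $X\times B\bt$ is $v\times\mathrm{tr}(1)$. The class $\mathrm{tr}(1)\in KO^{-1}(B\bt)\cong KO^{-1}(*)$ is $\eta$. So the Hopf bundle $\eta v$ extends over $LX_{h\bt}$, although its class $w_2$ is nonzero. The same example shows that Theorem \ref{good} fails for mod $2$ cohomology.

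\noindent\textbf{2.} Simple connectivity is needed in Theorem \ref{bundle} as well. Let $\xi$ be the canonical flat complex line bundle over the lens space $X=S^{2p-1}/C_p$, with $p$ odd. Its first Wu class is nonzero, so $2J(\xi)$ does not vanish at $p$. The eigenvalues of the covariant derivative on sections of $\gamma^*\xi$ are simple, and they depend only on the free homotopy class of the loop $\gamma$. Choose one eigenvalue for each class, taking $0$ for the trivial class. The eigenlines form an equivariant line bundle over $LX$, which restricts on the constant loops to $\xi$ with the trivial action.

\end{document}
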